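\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\Tmat}{\mathcal{T}_{\mathrm{mat}}}
\newcommand{\zt}{\widetilde{z}}
\newcommand{\cb}{\overline{c}}
\newcommand{\xs}{x^{\star}}
\newcommand{\fs}{f^{\star}}
\newcommand{\ls}{\ell^{\star}}

\title{Acceleration Meets Cutting Planes:\\ Convex Optimization in Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that minimizes any Lipschitz convex function on $\R^d$ to accuracy $\epsilon$ with $d^{17/6+o(1)}\operatorname{polylog}(1/\epsilon)$ arithmetic operations and $\Otil(d^{4/3})$ first-order queries. The fastest previous high-accuracy algorithms are cutting plane methods, which spend $\Otil(d^3)$ operations outside the oracle.

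More generally, for every $0<a\le 1/6$ the algorithm uses $\Otil(d^{1+2a})$ queries and $\Otil(d^{3-a+o(1)})$ operations. The total running time is therefore truly subcubic whenever the oracle is truly subquadratic. The same bounds hold for optimization over a convex body given by a separation oracle and an interior ball.

The algorithm combines acceleration with inverse maintenance in the high-accuracy regime. Acceleration lets us ask the queries in a sublinear number of batches, and each batch is handled by fast rectangular matrix multiplication.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the running time of general convex optimization. A convex $1$-Lipschitz function $f:\R^d\to\R$ is given by an oracle that returns a value and a subgradient. For $\epsilon>0$, the goal is a point $x$ with
\begin{equation}\label{eq:prob}
f(x)\le \min_{\|y\|_2\le 1} f(y)+\epsilon .
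\end{equation}

Subgradient descent solves this problem in $O(d/\epsilon^2)$ operations. In the high-accuracy regime, where only a polylogarithmic dependence on $1/\epsilon$ is allowed, the fastest algorithms are cutting plane methods. Vaidya's method \cite{Vai96} uses $\Otil(d)$ queries and $\Otil(d^{\omega+1})$ operations.\footnote{$\Otil(\cdot)$ hides polynomial factors in $\log d$ and $\log(1/\epsilon)$, and $\omega$ is the exponent of matrix multiplication.} Lee, Sidford and Wong \cite{LSW15} reduced the operation count to $\Otil(d^3)$, and Jiang, Lee, Song and Wong \cite{JLSW20} reduced it to $O(d^3\log(d/\epsilon))$. The latter paper also gives evidence that its cost of $d^2$ per query cannot be improved.

For structured objectives, running times have been lowered by two tools. \emph{Acceleration} reduces the number of iterations, and \emph{inverse maintenance} reduces the cost of each. Adil, Jiang and Kyng \cite{AJK24} made the two work together for low-accuracy $\ell_\infty$-regression. They proposed this combination as a route to faster algorithms for many objectives, and pointed to the lack of acceleration at high accuracy. We carry out such a combination at high accuracy, for every convex objective.

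\subsection{Our Results}

Let $\alpha$ be the dual exponent of matrix multiplication. We state the results here using the recent bound $\alpha\ge 1/2$ \cite{Uzn26}. The formal theorem holds for any matrix multiplication algorithm.

\begin{theorem}[Informal statement of Theorem~\ref{thm:time}]\label{thm:informal}
For every $0<a\le 1/6$, a randomized algorithm solves Problem~\eqref{eq:prob} with $\Otil(d^{1+2a})$ queries and $\Otil(d^{3-a+o(1)})$ arithmetic operations.
\end{theorem}

If a query costs $d^\beta$ with $\beta<2$, the total time is
\[
\Otil\big(d^{\max\{17/6,\ (7+\beta)/3\}+o(1)}\big).
\]
So we improve on \cite{LSW15,JLSW20} by a polynomial factor whenever their cubic term polynomially dominates their oracle cost. To our knowledge, no subcubic high-accuracy algorithm was known even for oracles that run in linear time. With the earlier bound $\alpha>0.321$ \cite{VXXZ24}, Theorem~\ref{thm:informal} holds for $a\le 0.107$.

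\begin{corollary}[Convex constraints]\label{cor:sep}
Let $K$ be a convex body given by a separation oracle, with $rB\subseteq K\subseteq B$, where $B$ is the unit ball. A point $x\in K$ with $f(x)\le\min_K f+\epsilon$ can be found within the bounds of Theorem~\ref{thm:informal}, times $\operatorname{polylog}(2/r)$.
\end{corollary}

\begin{corollary}[Submodular minimization]\label{cor:sfm}
Let $0<a\le1/6$. A submodular function on $d$ elements with integer values in $[-U,U]$ can be minimized with $d^{2+2a}\operatorname{polylog}(dU)$ evaluations and $d^{3-a+o(1)}\operatorname{polylog}(dU)$ other operations.
\end{corollary}

For comparison, the weakly polynomial algorithm of \cite{LSW15} and the strongly polynomial algorithm of Ene and Nguyen \cite{EN26} use $d^2$ evaluations and $d^3$ other operations, up to logarithmic factors.

\subsection{Background: The Ingredients of Fast Convex Optimization Methods}

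\paragraph{Inverse maintenance in cutting plane methods.}
A cutting plane method keeps a center and a matrix that describes the region where the optimum may lie. After each query it multiplies the new subgradient by the inverse of this matrix, and only then does it know where to query next. These $\Otil(d)$ sequential matrix-vector products cost $d^3$ in total, however cheaply the inverse is updated. Fast matrix multiplication can remove this cost only if many subgradients are available at once.

\paragraph{Acceleration via smoothing.}
Querying at many random points near $x$ reveals the Gaussian smoothing of $f$ on a ball around $x$. Together with acceleration, this gives algorithms with $\Otil(d^{1/3}\epsilon^{-2/3})$ rounds of queries \cite{BJL19,CJJ20,CJJ23}, improving on \cite{DBW12}. These methods use a fixed Euclidean metric, and their number of queries is polynomial in $1/\epsilon$. At high accuracy the Gaussian has to follow the shape of the level sets.

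\paragraph{One-sided cuts: an obstacle to smoothing.}
One would like to take the shape of the Gaussian from a cutting plane method. However, a cut bounds the optimum from one side only. If the center later moves far from the cut, the method discards it \cite{Vai96,AV95}, and its ellipsoid grows. A Gaussian that lies mostly in a convex set may safely shrink, but it cannot safely grow.

\paragraph{Prior inverse maintenance with acceleration.}
The algorithm of \cite{AJK24} solves $\ell_\infty$-regression with $n$ rows in $\Otil(n^{2+1/22.5}\operatorname{poly}(1/\epsilon))$ time when $\omega=2+o(1)$. Song \cite{Son26} has since solved linear programs in matrix multiplication time. Both algorithms rely on an explicit constraint matrix that can be preprocessed. In Problem~\eqref{eq:prob} the constraints are discovered adaptively.

\subsection{Discussion of Techniques}

\paragraph{Acceleration with a Gaussian that only shrinks.}
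We maintain a Gaussian that puts probability at least $0.9$ on a level set of $f$. We move it by small contractions towards a point proposed by a cutting plane method. Contraction steps of this kind appear in accelerated level and proximal methods \cite{Lan15,DN20}, and reusing samples for a nearby Gaussian is as in \cite{BJL19,CJJ23}. Our analysis tracks the probability of the level set rather than the mean of $f$. A step may lose a little probability, and Gaussian isoperimetry restores it. This permits small batches, and it needs no bound on the subgradients in the current metric.

\paragraph{A cutting plane method that rarely discards.}
The method keeps two matrices. One is formed from the cuts in use. The other also includes the discarded cuts, so it only grows, and its inverse gives the shape of the Gaussian. Discarding is rare, and a comparison of determinants shows that the difference between the matrices wastes few rounds. The components draw on the second-order perceptron \cite{CCG05}, the active set method of Lawson and Hanson \cite{LH74}, testing a hypothesis on fresh samples \cite{Ang88}, and online row sampling \cite{CMP16}.

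\paragraph{Future perspectives.}
Our query exponent can be arbitrarily close to $1$, but it remains open whether $\Otil(d)$ queries suffice for truly subcubic time. We need function values or an interior point, so the result does not cover the pure feasibility problem studied in \cite{JLSW20}. We count exact real operations and have not analyzed finite precision. We have not optimized constants or logarithmic factors.

\section{Technical Overview}

This section is informal and omits logarithmic factors. Fix a target value $\ls$, to be found by bisection, and a small parameter $\eta\approx d^{-a}$. If $h_q$ is the linearization of $f$ at $q$, then $\ls-h_q$ is a \emph{cut}: an affine function that is nonnegative near the optimum. A point $z$ satisfies a cut $c$ with \emph{margin} $\eta$ in the metric $M$ if $c(z)\ge\eta\|\nabla c\|_{M^{-1}}$.

\subsection{Acceleration via Gaussian Isoperimetry}

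Suppose that $\mathcal N(x,\tau^2M^{-1})$ gives probability $0.9$ to $\{f\le\ell\}$. For a proposed point $z$, we sample cuts from the Gaussian with the same covariance around $(1-\tau)x+\tau z$. Suppose that a point $\zt$ with $\|\zt-z\|_M\lesssim1$ satisfies all but a fraction $p$ of them with margin $\eta$. Then we move to
\[
x'=(1-\tau)x+\tau\zt,\qquad \ell'=(1-\tau)\ell+\tau\ls .
\]
By convexity, a sample point leaves the level set only if its cut is violated, so the step loses probability $O(p)$. The margin also brings in the points within $\eta$ standard deviations of the old level set, which gains probability $\Omega(\eta)$. Thus $p\approx\eta$ suffices. We can take $\tau\approx\eta/\sqrt d$, so about $\sqrt d/\eta$ moves bring $\ell$ close to $\ls$.

If the level set is thin, the margin may only be attainable in a larger metric $M'$. Lemma~\ref{lem:restore} shows that shrinking the Gaussian to match $M'$ then supplies the missing probability.

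\subsection{Cutting Planes with a Monotone Metric}

We search for $\zt$ by a second-order perceptron with step size $\eta$, stopped after $\eta^{-2}$ mistakes. Finding a mistake takes up to $1/p$ samples, so a batch has $\eta^{-3}$ queries. A round with $\eta^{-2}$ mistakes raises $\ln\det M$ by $1/\eta$, which can happen about $\eta d$ times.

Each increase of $M$ stands for a quadratic term, which we call a \emph{spring}. A spring treats its cut as if it were two-sided, and it must be \emph{released} when the center moves far from the cut. Each release uses up a constant amount of a potential, while each mistake adds only $\eta^2$. There are $d/\eta$ mistakes in total, and hence only $\eta d$ releases.

Let $H\preceq M$ be the matrix of the unreleased springs. If the cuts of a round push in a direction where $H$ is much smaller than $M$, we add a spring in that direction. This lowers $\ln\det M-\ln\det H$, which only releases can raise. So these rounds also number about $\eta d$.

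\paragraph{Runtime when $\alpha\ge1/2$.}
We store only a random $\eta$-fraction of the springs, about $d$ in total. A round then costs a few products of a $d\times d$ matrix with a $d\times\eta^{-3}$ matrix. For $\eta\ge d^{-1/6}$ each product takes $d^{2+o(1)}$ time. The $\eta d+\sqrt d/\eta$ rounds therefore use $d/\eta^2$ queries and $\eta d^{3+o(1)}$ operations.

\section{The Accelerated Cutting Plane Algorithm}\label{sec:alg}

We allow a slightly inexact oracle. It is a fixed measurable map from $q\in\R^d$ to an affine function $h_q$ such that
\begin{equation}\label{eq:oracle}
h_q\le f\ \text{ on }\R^d,\qquad h_q(q)\ge f(q)-\epsilon/d .
\end{equation}
Let $\xs$ minimize $f$ on the unit ball, and let $\fs=f(\xs)$. We assume that $\epsilon\le1/2$, that $d\ge\ln(1/\epsilon)$, and that $d$ exceeds a sufficiently large absolute constant. Adding dummy variables arranges this at the cost of polylogarithmic factors.

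Fix $1\le\lambda\le d^{1/4}$ and a sufficiently large absolute constant $C$, and set
\begin{gather*}
w=\frac{10^{-4}}{\ln d},\qquad \eta=\frac{w^2}{\lambda},\qquad \tau=\frac{\eta}{8\sqrt d},\qquad p=10^{-8}\eta,\\
n=\lfloor w^2/\eta^2\rfloor,\qquad b_0=\lceil 10p^{-1}\ln d\rceil,\qquad b=nb_0,\\
N_0=\lceil\tau^{-1}\ln(2/\epsilon)\rceil,\qquad N=\lceil C(d/\lambda)\ln^2 d\,\ln(d/\epsilon)\rceil .
\end{gather*}
Then $n=\Otil(\lambda^2)$ and $b=\Otil(\lambda^3)$. For large $d$ we have $n\le d$, $N\le d^3$ and $\tau,p\ge1/d$.

A \emph{cut} is an affine function that is nonnegative on $\xs+\epsilon B$. Nonnegative constants and nonnegative combinations of cuts are cuts. For a cut $s$ and a number $v\le2$, define the cut
\[
\pi(s,v)=(6-2v)s+v^2 .
\]
It satisfies the identity
\begin{equation}\label{eq:pi}
s^2-6s=(s-v)^2-\pi(s,v).
\end{equation}

\subsection{Processing a Batch of Cuts}

Algorithm~\ref{alg:batch} receives a point $z$, a matrix $M\succ0$ and $b$ cuts. It builds a list of cuts $s_1,s_2,\dots$. For this list we write
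\[
Q_j(y)=\|y-z\|_M^2+\eta\sum_{i\le j}\big(s_i(y)^2-6s_i(y)\big),\qquad
M_j=M+\eta\sum_{i\le j}\nabla s_i\nabla s_i^\top ,
\]
and we let $z_j$ be the minimizer of $Q_j$. Thus $Q_j(y)=\min Q_j+\|y-z_j\|_{M_j}^2$.

\begin{algorithm}[ht]
\caption{Process one batch}\label{alg:batch}
\begin{algorithmic}[1]
\Procedure{Batch}{$z,M,c_1,\dots,c_b$}
\State $j\gets0$
\For{$c=c_1,\dots,c_b$}
  \If{$c(z_j)<\eta\|\nabla c\|_{M_j^{-1}}$} \Comment{$c$ is a \emph{mistake}}
    \State $s_{j+1}\gets\eta+(c-c(z_j))/\|\nabla c\|_{M_j^{-1}}$, then $j\gets j+1$
    \State \textbf{if} $s_i(z_j)>1$ for some $i\le j$: fix this $i$, label the batch \emph{stretched}, \textbf{break}
    \State \textbf{if} $j=n$: label the batch \emph{full}, \textbf{break}
  \ElsIf{$b_0$ consecutive cuts have not been mistakes}
    \State label the batch \emph{settled}, \textbf{break}
  \EndIf
\EndFor
\If{the batch is stretched}
  \State $k\gets i-1$,\quad $\zt\gets(z_k+z_j)/2$,\quad $c^\circ\gets\frac\eta2\sum_{k<l\le j}\pi(s_l,s_l(z_j))$
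\Else
  \State $k\gets j$,\quad $\zt\gets z_j$,\quad $c^\circ\gets0$
\EndIf
\State $v_l\gets s_l(\zt)$ for $l\le k$,\quad $\cb\gets c^\circ+\eta\sum_{l\le k}\pi(s_l,v_l)$
\State \Return the label, $\zt$, $\cb$, and $(s_l,v_l)_{l\le k}$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Since $b=nb_0$, every batch receives a label.

\subsection{Maintaining the Center}

The center $z$ is always the minimizer of a quadratic $L$, which is initially $\|y\|_2^2$. A \emph{spring} is a pair $(s,v)$ of a cut and a number $v\le2$. \emph{Attaching} it adds $w(s-v)^2$ to $L$ and makes it \emph{active}. \emph{Releasing} it subtracts $w(s-2)^2$ from $L$ and makes it permanently inactive. Define
\[
H=I+w\sum_{\text{active}}\nabla s\nabla s^\top,\qquad
M=I+w\sum_{\text{ever attached}}\nabla s\nabla s^\top .
\]
Then $L(y)=\min L+\|y-z\|_H^2$. Also $I\preceq H\preceq M$, and $M$ never decreases. The two procedures of Algorithm~\ref{alg:center} preserve the invariant
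\begin{equation}\label{eq:inv}
s(z)\le2\quad\text{for every active spring }(s,v).
\end{equation}

\begin{algorithm}[ht]
\caption{Update the center}\label{alg:center}
\begin{algorithmic}[1]
\Procedure{Push}{$c$}
\State let $t\in[0,1]$ be largest such that $z+\frac t2H^{-1}\nabla c$ satisfies \eqref{eq:inv}
\State $L\gets L-tc$ \Comment{this moves the center to $z+\frac t2H^{-1}\nabla c$}
\State \textbf{if} $t<1$: release one active spring with $s(z)=2$ and \Return \textsc{false}
\State \Return \textsc{true}
\EndProcedure
\Procedure{Attach}{a list of springs}
\State $u_i\gets s_i(z)$ for every active spring $i$
\State attach each spring $(s_i,v_i)$ of the list in order, and set $u_i\gets v_i$
\While{$s_i(z)>2$ for some active $i$}
  \State move $u$ along the segment towards $(s_i(z))_i$ as far as $u\le 2$ allows
  \State release one active spring with $u_i=2$ and delete its coordinate from $u$
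\EndWhile
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{The Main Algorithm}

\begin{algorithm}[ht]
\caption{Accelerated cutting plane method for a target value $\ls$}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{Solve}{$\ls$}
\State $x\gets0$,\quad $L\gets\|\cdot\|_2^2$
\While{$x$ has been moved fewer than $N_0$ times} \Comment{one \emph{round}}
  \State query $b$ independent points $q_1,\dots,q_b\sim\mathcal N\big((1-\tau)x+\tau z,\ \tau^2M^{-1}\big)$
  \State run \Call{Batch}{$z,M,\ls-h_{q_1},\dots,\ls-h_{q_b}$}
  \State $\nu\gets\frac12\|\nabla\cb\|_{H^{-1}}$
  \If{$\nu>40w$}
    \State $s\gets\cb/(2\nu)$
    \State \textbf{if} \Call{Push}{$6ws$}: \Call{Attach}{$(s,0)$}
  \ElsIf{\Call{Push}{$\cb$}}
    \State keep each $(s_l,v_l)$, $l\le k$, independently with probability $\eta/w$ \label{line:sample}
    \State \Call{Attach}{the kept springs}
    \State \textbf{if} the batch is settled: $x\gets(1-\tau)x+\tau\zt$ \Comment{move}
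  \EndIf
\EndWhile
\State \Return $x$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:main} aborts if it would exceed $N$ rounds, $N$ releases, or $\lambda N$ springs. It also aborts on a mistake with zero gradient, which is impossible when $\ls\ge\fs$.

\begin{theorem}\label{thm:main}
If $\ls\ge\fs+\epsilon$, then with probability at least $1/2$ Algorithm~\ref{alg:main} does not abort and returns $x$ with $f(x)\le\ls+2\epsilon$.
\end{theorem}

\section*{Organization of Appendix}

Appendix~\ref{sec:prelim} collects the probabilistic tools. Appendix~\ref{sec:batch} analyzes Algorithm~\ref{alg:batch}, and Appendix~\ref{sec:center} proves the potential bounds for the center and the two metrics. Appendix~\ref{sec:accel} analyzes the moves and proves Theorem~\ref{thm:main}. Appendix~\ref{sec:time} bounds the running time and proves Theorem~\ref{thm:informal}. Appendix~\ref{sec:missing} proves the corollaries.

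\appendix

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic notation.}
We write $\|y\|_M=(y^\top My)^{1/2}$. The letter $G$ denotes a standard Gaussian vector, $\gamma$ its law, and $\Phi$ the standard normal distribution function. We use the tail bound $\Pr[\|G\|_2>2\sqrt d]\le e^{-d/2}$.

\paragraph{Model of computation.}
Real arithmetic, comparisons, square roots, and Gaussian and uniform draws have unit cost. $\Tmat(d,d,k)\ge d^2$ is the cost of multiplying a $d\times d$ matrix by a $d\times k$ matrix with a bilinear algorithm. As usual, the same bound applies when the three dimensions are permuted. For $k\le d^\alpha$ it is $d^{2+o(1)}$.

\paragraph{Probabilistic tools.}

\begin{fact}[Matrix Chernoff bound \cite{Tro12}]\label{fact:chernoff}
Let $S$ be a sum of independent random $d\times d$ matrices $X_i$, with $\E S\succ0$ and $0\preceq X_i\preceq w\,\E S$. Then $\frac12\E S\preceq S\preceq2\,\E S$ with probability at least $1-2de^{-1/(8w)}$.
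\end{fact}

\begin{fact}[Gaussian isoperimetry \cite{Bor75}]\label{fact:iso}
For closed $K$ and $t\ge0$, $\gamma(K+tB)\ge\Phi(\Phi^{-1}(\gamma(K))+t)$.
\end{fact}

\begin{fact}[Ehrhard's inequality \cite{Ehr83}]\label{fact:ehr}
For convex $K,K'$ of positive measure and $0<t<1$,
\[
\Phi^{-1}(\gamma(tK+(1-t)K'))\ge t\,\Phi^{-1}(\gamma(K))+(1-t)\,\Phi^{-1}(\gamma(K')).
\]
\end{fact}

The next two lemmas are standard, and we include their short proofs.

\begin{lemma}\label{lem:gauss}
Let $K$ be closed and convex, and let $m=\gamma(K)$.
\begin{enumerate}
\item[(a)] If $0\le t\le1$, then $\gamma(K+tB)\ge m+tm(1-m)/4$.
\item[(b)] If $m\ge\Phi(t)$ with $t>0$, then $tB\subseteq K$ and $\gamma(2K)\ge\Phi(2t)$.
\item[(c)] If $0\prec S'\preceq S$ and $\mathcal N(0,S)$ gives $K$ probability more than $1/2$, then $\mathcal N(0,S')$ gives $K$ at least the same probability.
\end{enumerate}
\end{lemma}

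\begin{proof}
(a) The Mills ratio bound gives $\Phi'\ge\frac12\Phi(1-\Phi)$, so $\ln\frac{\Phi}{1-\Phi}$ has derivative at least $1/2$. By Fact~\ref{fact:iso},
\[
\gamma(K+tB)\ge\frac{me^{t/2}}{1-m+me^{t/2}}\ge m+m(1-m)(1-e^{-t/2})\ge m+\frac{tm(1-m)}4 .
\]

(b) If a point of $tB$ were outside $K$, then $K$ would lie in a halfspace of measure less than $\Phi(t)$. Hence $2K=K+K\supseteq K+tB$, and Fact~\ref{fact:iso} applies.

(c) We may assume $K\ne\R^d$. The function $u(y)=\Phi^{-1}(\Pr[y+S'^{1/2}G\in K])$ is finite, and it is concave by Fact~\ref{fact:ehr}. So $u(y)\le u(0)+g^\top y$ for some vector $g$. With $Y\sim\mathcal N(0,S-S')$,
\[
\Pr[S^{1/2}G\in K]=\E\,\Phi(u(Y))\le\Phi\Big(u(0)\big/\sqrt{1+g^\top(S-S')g}\Big).
\]
The left side exceeds $1/2$. Therefore $u(0)>0$, and the right side is at most $\Phi(u(0))$.
\end{proof}

\begin{lemma}[Change of measure]\label{lem:change}
Let $0<p\le1/e$. Let $A\succ0$ and $y\in\R^d$ satisfy $\frac12I\preceq A^2\preceq I$ and $\|y\|_2^2+\|I-A^2\|_F^2\le1/\ln(1/p)$. If $\gamma(\mathcal E)\le p$, then $\Pr[y+AG\in\mathcal E]\le e^2p$.
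\end{lemma}

\begin{proof}
Let $r=\ln(1/p)$, and let $\rho$ be the density of $y+AG$ with respect to $\gamma$. Choose an orthonormal basis in which $I-A^2$ is diagonal, with entries $\delta_i\in[0,1/2]$. Gaussian integration gives
\[
\ln\E\rho(G)^r=\sum_i\Big[-\frac{r-1}2\ln(1-\delta_i)-\frac12\ln(1+(r-1)\delta_i)+\frac{r(r-1)y_i^2}{2(1+(r-1)\delta_i)}\Big].
\]
Use $-\ln(1-\delta_i)\le\delta_i+\delta_i^2$, and $\ln(1+t)\ge t-t^2/2$ for $t\ge0$. The sum is then at most $r^2\sum_i(\delta_i^2+y_i^2)\le r$. By H\"older's inequality, the probability is at most $e\cdot p^{1-1/r}=e^2p$.
\end{proof}

In Appendices~\ref{sec:batch} to~\ref{sec:accel} we assume $\ls\ge\fs+\epsilon$. Since $f$ is $1$-Lipschitz, every $\ls-h_q$ is then a cut.

\section{Guarantees of Algorithm~\ref{alg:batch}: Processing a Batch}\label{sec:batch}

\begin{lemma}\label{lem:batch}
The output of Algorithm~\ref{alg:batch} has the following properties.
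\begin{enumerate}
\item[(a)] For $l\le k$, $s_l$ is a cut, $\|\nabla s_l\|_{M_{l-1}^{-1}}=1$, and $v_l\le2$. Also $c^\circ$ and $\cb$ are cuts.
\item[(b)] There is a number $\mu\ge-15w^2$ such that
\[
\nabla\cb=2M(\zt-z),\qquad \cb(z)=-\mu-\|\zt-z\|_M^2 .
\]
If the batch is stretched, then $\mu\ge1/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a mistake, $s_{j+1}$ is a positive multiple of $c$ plus a positive constant, so it is a cut. It has $s_{j+1}(z_j)=\eta$ and $\|\nabla s_{j+1}\|_{M_j^{-1}}=1$. Therefore
\[
\min Q_{j+1}\ge\min(Q_j-6\eta s_{j+1})=\min Q_j-6\eta^2-9\eta^2 .
\]
This gives $\min Q_j\ge-15n\eta^2\ge-15w^2$ for every $j$. Direct minimization gives
\begin{equation}\label{eq:step}
z_{j+1}=z_j+\frac{\eta(3-\eta)}{1+\eta}\,M_j^{-1}\nabla s_{j+1}.
\end{equation}
This step has $M_j$-norm at most $3\eta$, and $\|\nabla s_l\|_{M_j^{-1}}\le1$ for all $l\le j+1$. So each $s_l$ changes by at most $3\eta$ in the step. By the stopping rule, $s_l(z_j)\le1+3\eta\le2$ whenever $l\le j$. Part (a) follows.

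For (b), we first show that
\begin{equation}\label{eq:Qk}
Q_k(y)-c^\circ(y)=\mu+\|y-\zt\|_{M_k}^2
\end{equation}
with $\mu$ as claimed. If the batch is not stretched, take $\mu=\min Q_k$.

Suppose it is stretched, and let $j$ be the final index. By \eqref{eq:pi},
\[
Q_j=Q_k-2c^\circ+\eta\sum_{k<l\le j}(s_l-s_l(z_j))^2 .
\]
Hence $Q_k(y)-2c^\circ(y)=\min Q_j+\|y-z_j\|_{M_k}^2$. Averaging this with $Q_k(y)=\min Q_k+\|y-z_k\|_{M_k}^2$ gives \eqref{eq:Qk} with
\[
\mu=\tfrac12(\min Q_j+\min Q_k)+\tfrac14\|z_j-z_k\|_{M_k}^2 .
\]
We have $\|z_j-z_k\|_{M_k}\ge s_{k+1}(z_j)-s_{k+1}(z_k)>1-\eta$. So $\mu\ge(1-\eta)^2/4-15w^2\ge1/5$.

Finally, subtract $\eta\sum_{l\le k}(s_l-v_l)^2$ from both sides of \eqref{eq:Qk}. By \eqref{eq:pi}, the result is
\[
\|y-z\|_M^2-\cb(y)=\mu+\|y-\zt\|_M^2 .
\]
Taking the gradient and the value at $y=z$ proves (b).
\end{proof}

\section{Guarantees of Algorithm~\ref{alg:center}: Stability of the Metric}\label{sec:center}

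\subsection{Definitions and Basic Properties}

\paragraph{Types of rounds.}
A round is \emph{interrupted} if \textsc{Push} returns \textsc{false}. The other rounds fall into five types, where $z$ and $M$ are taken at the start of the round.
\begin{itemize}
\item If $\nu>40w$, the round is \emph{deep} when $\|\zt-z\|_M\ge\nu/2$, and \emph{stale} otherwise.
\item If $\nu\le40w$, the round is \emph{stretched}, \emph{full} or \emph{moving}, according to whether the batch is stretched, full or settled.
\end{itemize}
By Lemma~\ref{lem:batch}(b) and $H\preceq M$,
\begin{equation}\label{eq:nu}
\|\zt-z\|_M=\tfrac12\|\nabla\cb\|_{M^{-1}}\le\nu .
\end{equation}

\paragraph{Good rounds.}
If Line~\ref{line:sample} of Algorithm~\ref{alg:main} is executed, let $M_j'=M+w\sum\nabla s_l\nabla s_l^\top$, where the sum is over the kept indices $l\le j$. A round is \emph{good} if the following conditions hold whenever they apply.
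\begin{enumerate}
\item[(G1)] If the batch is settled, a fresh cut from this round's distribution is a mistake for $(z_k,M_k)$ with probability at most $p$.
\item[(G2)] If Line~\ref{line:sample} is executed, then $\frac12M_j\preceq M_j'\preceq2M_j$ for all $j\le k$.
\item[(G3)] If the round is full, at least $\lambda/(4w)$ springs are kept.
\end{enumerate}

\begin{lemma}\label{lem:good}
Conditioned on the past, each round is good with probability at least $1-d^{-5}$.
\end{lemma}

\begin{proof}
The cuts are independent and are read in order. A state $(z_j,M_j)$ with mistake probability above $p$ survives $b_0$ cuts with probability at most $e^{-pb_0}\le d^{-10}$. So (G1) fails with probability at most $nd^{-10}$.

Now condition on the batch. We have $\E M_j'=M_j$, and $w\nabla s_l\nabla s_l^\top\preceq wM_{l-1}\preceq wM_j$ for $l\le j$. Split $M$ into $\lceil1/w\rceil$ equal deterministic summands and apply Fact~\ref{fact:chernoff}. Then (G2) fails with probability at most $2nde^{-1/(8w)}$.

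In a full round the expected number of kept springs is $n\eta/w\ge\lambda/(2w)$. By the scalar Chernoff bound, (G3) fails with probability at most $e^{-1/(16w)}$.
\end{proof}

From now on, $R$ is the number of releases so far, and $\Sigma=\sum s(\xs)$ is summed over all springs attached so far. Both are nondecreasing.

\subsection{Change in \texorpdfstring{$\min L$}{min L}}

For a vector $u$ indexed by the active springs, define
\[
\Psi(u)=\min_y\Big[L(y)-w\sum_{i\text{ active}}(s_i(y)-u_i)^2\Big].
\]
The expression in brackets is $\|y\|_2^2$ plus an affine function of $y$, and it is concave in $u$. So $\Psi$ is concave and $\Psi\le\min L$. Equality holds at $u=(s_i(z))_i$, because the expression is then stationary at $y=z$.

\begin{lemma}\label{lem:ops}
\textsc{Push}$(c)$ changes $\min L$ by $-t\,c(z)-\frac{t^2}4\|\nabla c\|_{H^{-1}}^2$, where $z$ and $H$ are taken before the call. \textsc{Attach} does not decrease $\min L$.
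\end{lemma}

\begin{proof}
The formula for subtracting $tc$ follows by completing the square. Releasing a spring with $s(z)=2$ changes neither the value nor the gradient of $L$ at the center. So it changes neither the center nor $\min L$.

\textsc{Attach} starts with $\Psi(u)=\min L$. Attaching a spring with $u_i=v_i$, or releasing one with $u_i=2$, leaves the expression in brackets unchanged. Moving $u$ towards the maximizer $(s_i(z))_i$ does not decrease the concave function $\Psi$. At the end, $\min L\ge\Psi(u)$.
\end{proof}

\begin{lemma}\label{lem:minL}
Each round decreases $\min L$ by at most $1615w^2$. Each deep or stretched round increases it by at least $w^2$.
\end{lemma}

\begin{proof}
We use Lemmas~\ref{lem:batch}(b) and~\ref{lem:ops}. If $\nu\le40w$, the change is at least $t\mu-\nu^2\ge-1615w^2$. In a stretched round $t=1$, and the change is at least $1/5-1600w^2\ge w^2$.

If $\nu>40w$, then $\|\nabla s\|_{H^{-1}}=1$ and
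\[
s(z)=\frac{-\mu-\|\zt-z\|_M^2}{2\nu}\le\frac w5-\frac{\|\zt-z\|_M^2}{2\nu}.
\]
The change is at least $-6wt\,s(z)-9w^2\ge-11w^2$. In a deep round $t=1$ and $\|\zt-z\|_M^2/(2\nu)\ge\nu/8\ge5w$. The change is then at least $30w^2-11w^2$.
\end{proof}

\begin{lemma}\label{lem:potential}
Let $T\le N$ be a stopping time. At the end of round $T$,
\[
\E\big[\min L+2w\Sigma+4wR\big]\le1 .
\]
\end{lemma}

\begin{proof}
Let $P$ be the sum of the cuts $tc$ subtracted by \textsc{Push} so far, and define
\[
Y=w\sum_{\text{ever attached}}\pi(s,v)(\xs)-P(\xs).
\]
At the end of a round, put $u=s(z)$ for each active spring and $u=2$ for each released spring. Then $u\le2$ by \eqref{eq:inv}. Since $s(\xs)\ge0$, at the point $\xs$ we have
\[
(s-v)^2-(s-u)^2=2(u-v)s+v^2-u^2\le\pi(s,v)-2s-u^2 .
\]
Recall that $\min L=\Psi((s_i(z))_i)$. Substituting $y=\xs$ in the definition of $\Psi$ gives
\begin{equation}\label{eq:Y}
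\min L\le\|\xs\|_2^2+Y-2w\Sigma-4wR .
\end{equation}

It remains to show $\E Y\le0$ at time $T$. Initially $Y=0$. An interrupted round does not increase $Y$, since cuts are nonnegative at $\xs$. A deep or stale round leaves $Y$ unchanged, since $w\pi(s,0)=6ws$. In any other round, the change in $Y$ averaged over the coins of Line~\ref{line:sample} is
\[
\eta\sum_{l\le k}\pi(s_l,v_l)(\xs)-\cb(\xs)=-c^\circ(\xs)\le0 .
\]
The type of the round is determined before these coins are tossed. By \eqref{eq:Y} and Lemma~\ref{lem:minL}, $Y+1+1615w^2N\ge0$ during the first $N$ rounds. This is therefore a nonnegative supermartingale, and optional stopping gives $\E Y\le0$.
\end{proof}

\subsection{Change in the Determinants}

\begin{lemma}\label{lem:det}
Suppose that all rounds so far are good. Then:
\begin{enumerate}
\item[(a)] At most $5R$ rounds are stale.
\item[(b)] At most $6(d/w)\ln(1+\Sigma/\epsilon)$ springs were kept in Line~\ref{line:sample}.
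\item[(c)] At most $24(d/\lambda)\ln(1+\Sigma/\epsilon)$ rounds are full.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_1,g_2,\dots$ be the gradients of all springs in order of attachment, and let $\mathcal A$ index the currently active ones. Define
\[
m_i=g_i^\top\Big(I+w\sum_{j<i}g_jg_j^\top\Big)^{-1}g_i,\qquad
m_i'=g_i^\top\Big(I+w\sum_{j<i,\ j\in\mathcal A}g_jg_j^\top\Big)^{-1}g_i\ \ge m_i .
\]
By the matrix determinant lemma,
\[
\ln\det M=\sum_i\ln(1+wm_i),\qquad \ln\det H=\sum_{i\in\mathcal A}\ln(1+wm_i').
\]

A spring kept in Line~\ref{line:sample} has $1/2\le m_i\le2$, by Lemma~\ref{lem:batch}(a) and (G2). By \eqref{eq:nu}, the spring of a deep round has $m_i\le1$, and the spring of a stale round has $m_i\le1/4$. The spring of a stale round also has $m_i'\ge1$. Indeed, $\|g_i\|_{H^{-1}}=1$ just before it was attached, and every earlier spring that is active now was active then.

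Suppose there are $N_{\rm stale}$ stale rounds. At least $N_{\rm stale}-R$ of their springs are active. Since $\ln(1+w)-w/4\ge w/2$,
\[
0\le\ln\det M-\ln\det H\le2wR-\frac w2(N_{\rm stale}-R).
\]
This proves (a).

Every cut satisfies $s(\xs)\ge\epsilon\|\nabla s\|_2$. Hence $M\preceq(1+\Sigma/\epsilon)^2I$ and $\ln\det M\le2d\ln(1+\Sigma/\epsilon)$. Each kept spring contributes at least $\ln(1+w/2)\ge w/3$ to $\ln\det M$, which proves (b). Part (c) follows from (b) and (G3).
\end{proof}

\section{Guarantees of Algorithm~\ref{alg:main}: Acceleration}\label{sec:accel}

\subsection{Restoring the Probability}

The next lemma says that enlarging a convex set by an ellipsoid, and then shrinking the Gaussian to the shape of that ellipsoid, makes up for a small loss of probability. The ellipsoid may be arbitrarily thin.

\begin{lemma}\label{lem:restore}
Let $K,K'$ be closed convex sets, $0\prec D\preceq I$, and $0<\theta\le1$. Suppose that
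\[
\gamma(K)\ge0.9,\qquad \gamma\big((K+\theta DB)\setminus K'\big)\le10^{-6}\theta .
\]
Then $\Pr[DG\in K']\ge0.9$.
\end{lemma}

\begin{proof}
Write $\kappa=10^{-6}$. If $\gamma(K')\ge0.9$, apply Lemma~\ref{lem:gauss}(c). Otherwise $\gamma(K')<\gamma(K)$, and the hypothesis gives
\begin{equation}\label{eq:close}
\gamma(K+\theta DB)-\gamma(K)\le\kappa\theta,\qquad \gamma(K'\setminus K)\le\gamma(K\setminus K')\le\kappa .
\end{equation}

Let $U$ be spanned by the eigenvectors of $D$ with eigenvalue at least $1/2$, and let $V=U^\perp$. For $v\in V$, let $m(v)$ be the standard Gaussian measure in $U$ of the section $\{u\in U:u+v\in K\}$. Define $m'(v)$ in the same way for $K'$. Expectations below are over a standard Gaussian $v\in V$.

The set $\theta DB$ contains the ball of radius $\theta/2$ in $U$. Applying Lemma~\ref{lem:gauss}(a) to each section and using \eqref{eq:close}, we get $\E[m(1-m)]\le8\kappa$. Also $\E|m-m'|\le2\kappa$ by \eqref{eq:close}. Hence
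\[
\E[m'(1-m')]\le10\kappa,\qquad \E m'\ge0.9-\kappa .
\]

Let $W=\{v:m'(v)\ge0.99\}$. This set is closed, and it is convex by Fact~\ref{fact:ehr}. Outside $W$ we have $m'\le100\,m'(1-m')$. So the Gaussian measure of $W$ in $V$ is at least $0.9-1001\kappa>\Phi(1.2)$. By Lemma~\ref{lem:gauss}(b), $2W$ has measure at least $\Phi(2.4)>0.99$.

It follows that the centered Gaussian with covariance $I_U\oplus\frac14I_V$ gives $K'$ probability at least $0.99^2>0.9$. Since $D^2\preceq I_U\oplus\frac14I_V$, Lemma~\ref{lem:gauss}(c) completes the proof.
\end{proof}

\subsection{Change in the Level}

For the analysis, define a level $\ell$. It starts at $\ls+2$, and each moving round replaces it by
\[
\ell'=(1-\tau)\ell+\tau\ls+\epsilon/d .
\]

\begin{lemma}\label{lem:level}
As long as all rounds are good, $\Pr[f(x+\tau M^{-1/2}G)\le\ell]\ge0.9$.
\end{lemma}

\begin{proof}
Initially $f(0)\le\fs+1\le\ls+1$, and $\tau\|G\|_2\le1$ with probability at least $0.9$. A round that is not moving leaves $x$ and $\ell$ unchanged and can only increase $M$. So Lemma~\ref{lem:gauss}(c) preserves the claim in such a round.

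Consider a moving round, which changes $(x,M,\ell)$ to $(x',M',\ell')$. The argument below is invariant under linear changes of variables, so we assume $M=I$. Define
\begin{gather*}
S=M'^{-1/2}\preceq I,\qquad A=(1-\tau)I+\tau S,\\
K=\{g:f(x+\tau g)\le\ell\},\qquad K'=\{g:f(x'+\tau Ag)\le\ell'\}.
\end{gather*}
Call $g$ \emph{regular} if $\|g\|_2\le2\sqrt d$ and the cut at $q=x'+\tau Ag$ is not a mistake for $(\zt,M_k)$.

\paragraph{Most points are regular.}
The round sampled the points $(1-\tau)x+\tau z+\tau G$. The point $q$ corresponds to $G=(\zt-z)+Ag$. By \eqref{eq:nu},
\[
\|\zt-z\|_2^2+\|I-A^2\|_F^2\le1600w^2+4\tau^2d\le1/\ln d\le1/\ln(1/p).
\]
By (G1) and Lemma~\ref{lem:change}, the points that are not regular have measure at most $e^2p+e^{-d/2}\le8p$.

\paragraph{Regular points near $K$ lie in $K'$.}
Let $g=g_0+\frac\eta4Sv$ be regular, with $g_0\in K$ and $v\in B$. Then
\[
q=(1-\tau)(x+\tau g_0)+\tau(\zt+y),\qquad\text{where } y=S\Big((1-\tau)\frac\eta4v+\tau g\Big).
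\]
We have $\|y\|_{M'}\le\eta/4+2\tau\sqrt d=\eta/2$. By (G2), $M_k\preceq2M'$, so $\|y\|_{M_k}\le\eta$. The cut $\ls-h_q$ is not a mistake, and therefore $h_q(\zt+y)\le\ls$. Also $h_q(x+\tau g_0)\le f(x+\tau g_0)\le\ell$. Since $h_q$ is affine, \eqref{eq:oracle} gives
\[
f(q)\le h_q(q)+\epsilon/d\le(1-\tau)\ell+\tau\ls+\epsilon/d=\ell'.
\]
Thus $g\in K'$.

\paragraph{Shrinking the Gaussian.}
Let $D=A^{-1}S$. It commutes with $S$ and satisfies $0\prec D\preceq I$ and $D\preceq2S$. Hence $\frac\eta8DB\subseteq\frac\eta4SB$, and
\[
\gamma\big((K+\tfrac\eta8DB)\setminus K'\big)\le8p\le10^{-6}\cdot\tfrac\eta8 .
\]
By Lemma~\ref{lem:restore}, $DG\in K'$ with probability at least $0.9$. Since $AD=S$, this is the event $f(x'+\tau M'^{-1/2}G)\le\ell'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Consider the algorithm without its limits on releases and springs. Let $T$ be the first round that is not good, or is the $N_0$-th moving round, or is round $N$. All counts below are taken at the end of round $T$.

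Write $N'=(d/\lambda)\ln^2d\,\ln(d/\epsilon)$. The constants in $O(\cdot)$ below do not depend on $C$. Since $\lambda\le d^{1/4}$,
\[
N_0=O\big(\lambda\sqrt d\,\ln^2d\,\ln(2/\epsilon)\big)=O(N').
\]

\paragraph{Full rounds.}
By Lemmas~\ref{lem:minL} and~\ref{lem:potential}, $\E\Sigma\le(1+1615w^2N)/(2w)\le d^4$. Jensen's inequality gives $\E\ln(1+\Sigma/\epsilon)=O(\ln(d/\epsilon))$. The first $T-1$ rounds are good, so Lemma~\ref{lem:det}(c) gives $\E N_{\rm full}=O(N')$.

\paragraph{The other rounds.}
Each interrupted round releases a spring. By Lemma~\ref{lem:det}(a), at most $5R+1$ rounds are stale. Let $N_+$ be the number of deep or stretched rounds. The number of all remaining rounds is then at most $6R+1+N_{\rm full}+N_0$. By Lemmas~\ref{lem:minL} and~\ref{lem:potential},
\[
\E\big[w^2N_++4wR\big]\le1+1615w^2\,\E\big[6R+1+N_{\rm full}+N_0\big].
\]
Since $6\cdot1615\,w\le1$, the term in $R$ on the right is absorbed by the left side. This gives
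\[
\E N_++\E R=O(w^{-2}+N')=O(N'),
\]
and hence $\E T=O(N')$. By Lemma~\ref{lem:det}(b), the number of springs is at most $T+n+6(d/w)\ln(1+\Sigma/\epsilon)$. Its expectation is $O(\lambda N')$.

\paragraph{Conclusion.}
For large $C$, Markov's inequality shows that with probability at least $3/4$ we have $T<N$, $R\le N$, and at most $\lambda N$ springs. By Lemma~\ref{lem:good}, all $T$ rounds are good with probability at least $1-Nd^{-5}\ge3/4$.

When both events occur, the algorithm makes $N_0$ moves without aborting. The final level satisfies
\[
\ell-\ls\le2(1-\tau)^{N_0}+\frac{\epsilon}{d\tau}\le2\epsilon .
\]
Lemma~\ref{lem:level} and Lemma~\ref{lem:gauss}(b) then give $f(x)\le\ell\le\ls+2\epsilon$.
\end{proof}

\section{Time Complexity Using Batched Inverse Maintenance}\label{sec:time}

\begin{theorem}\label{thm:time}
Under the assumptions of Section~\ref{sec:alg}, let $1\le\lambda\le d^{1/4}$. There is a randomized algorithm that, with probability at least $1-1/d$, finds $x$ with $f(x)\le\fs+5\epsilon$. It makes $\Otil(\lambda^2d)$ queries in $\Otil(d/\lambda)$ batches, and its number of other operations is
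\[
\Otil\Big(\frac d\lambda\cdot\Tmat\big(d,d,\lceil\lambda^3\rceil\big)\Big).
\]
\end{theorem}

Theorem~\ref{thm:informal} follows by taking $\lambda=d^a$ with $3a\le\alpha$ and rescaling $\epsilon$.

\begin{proof}
We first bound the cost of one call to Algorithm~\ref{alg:main}, for any $\ls$. We store the springs, the coefficients of $L$, and the matrices $M^{-1}$ and $H^{-1}$. The number $m$ of springs is at most $\lambda N=\Otil(d)$. Write $\mathcal T=\Tmat(d,d,\lceil\lambda^3\rceil)\ge d^2$.

\paragraph{Sampling.}
Let $Z\in\R^{d\times m}$ have the gradients of all springs as its columns, so that $M=I+wZZ^\top$. For independent standard Gaussian vectors $G,G'$, the vector $M^{-1}(G+\sqrt w\,ZG')$ has covariance $M^{-1}$. So all $b$ query points of a round are generated in $\Otil(\mathcal T)$ operations.

\paragraph{Processing a batch.}
Let $Y\in\R^{d\times b}$ have the gradients of the cuts as its columns. We compute $Y^\top M^{-1}Y$ and the values $c_l(z)$ in $\Otil(\mathcal T)$ operations. Algorithm~\ref{alg:batch} then needs only the $b\times b$ matrix $Y^\top M_j^{-1}Y$ and the values $c_l(z_j)$.

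At each mistake we update the matrix by the Sherman--Morrison formula and the values by \eqref{eq:step}, and we save the old values. The total cost is $O(nb^2)=\Otil(\lambda^8)\le\Otil(d^2)$. The saved values determine $\cb$ as a combination of the input cuts and a constant. By Lemma~\ref{lem:batch}(b), $\zt=z+\frac12M^{-1}\nabla\cb$.

\paragraph{Updating the center.}
A round attaches at most $n$ springs. By the Woodbury identity, updating $L$, $M^{-1}$ and $H^{-1}$ costs $\Otil(\mathcal T+n^3)=\Otil(\mathcal T)$. A call to \textsc{Push} costs $O(d^2+md)$. So does each release, including the rank-one update of $H^{-1}$ and the recomputation of $z$ and of all values $s_i(z)$.

\paragraph{Total runtime.}
There are at most $N=\Otil(d/\lambda)$ rounds and at most $N$ releases. One call therefore takes $\Otil(N\mathcal T)$ operations and $Nb=\Otil(\lambda^2d)$ queries.

\paragraph{Finding the target value.}
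We maintain a number $\ell_-\le\fs+\epsilon$, a number $\ell_+$, and a point of value at most $\ell_++3\epsilon$. Initially $\ell_+=h_0(0)$, $\ell_-=\ell_+-1$, and the point is $0$.

Let $\ls$ be the midpoint of $[\ell_-,\ell_+]$, and call Algorithm~\ref{alg:main} independently $\lceil3\log_2d\rceil$ times. If some call returns $x$ with $h_x(x)\le\ls+2\epsilon$, keep $x$ and set $\ell_+=\ls$. Otherwise set $\ell_-=\ls$. By Theorem~\ref{thm:main}, this step violates the invariant with probability at most $d^{-3}$.

After $\lceil\log_2(1/\epsilon)\rceil\le2d$ steps we have $\ell_+\le\ell_-+\epsilon$. The stored point then has value at most $\fs+5\epsilon$.
\end{proof}

\section{Missing Proofs}\label{sec:missing}

\subsection*{Proof of Corollary~\ref{cor:sep}}

\begin{proof}
Let $\|y\|_K=\inf\{t>0:y/t\in K\}$, which is at most $\|y\|_2/r$. Define
\[
\varphi(y)=\max\Big\{0,\ \|y\|_K-1,\ \frac2r(\|y\|_2-1)\Big\}.
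\]
This function is convex and $(2/r)$-Lipschitz, and it vanishes on $K$.

We construct an oracle for $\varphi$ with any prescribed error $\xi>0$. If $q\in K$, return the zero function. If $\|q\|_2\ge2$, the third term is the largest, and we return its linearization.

Otherwise $1<\|q\|_K\le2/r$. Bisection with $O(\log(2/(r\xi)))$ separation queries finds $t\ge\max\{1,\|q\|_K-\xi\}$ with $q/t\notin K$. Since $0$ is interior to $K$, the separating hyperplane at $q/t$ can be scaled so that $g^\top y\le1$ on $K$ and $g^\top q=t$. Then $g^\top y-1$ is a minorant of $\|y\|_K-1$ with error at most $\xi$ at $q$. Return this function or the linearization of the third term, whichever is larger at $q$.

Apply Theorem~\ref{thm:time} to the $1$-Lipschitz function $\frac r3(f+\varphi)$, with accuracy a small multiple of $r\epsilon$. This gives $y$ with $f(y)+\varphi(y)\le\min_Kf+\epsilon/2$. Compute $t$ with $\varphi(y)\le t-1\le\varphi(y)+\epsilon/2$. Then $y/t\in K$ and $\|y-y/t\|_2\le t-1$. Hence $f(y/t)\le\min_Kf+\epsilon$.
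\end{proof}

\subsection*{Proof of Corollary~\ref{cor:sfm}}

\begin{proof}
We use standard properties of the Lov\'asz extension \cite{Lov83}. It is convex and $O(U\sqrt d)$-Lipschitz on $\R^d$, and its minimum over $[0,1]^d$ equals the minimum of the set function. Its value and a subgradient are computed by one sort and $O(d)$ evaluations. Its value at a point of $[0,1]^d$ is an average of the values of the at most $d+1$ threshold sets of that point.

After translating and rescaling, Corollary~\ref{cor:sep} finds a point of $[0,1]^d$ whose value is within $1/2$ of the minimum. By integrality, its best threshold set is a minimizer. Sorting and separation over the cube take $d^{2+2a}\operatorname{polylog}(dU)$ operations in total, which is within the stated bound.
\end{proof}

\end{document}
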